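\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{question*}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\widetilde S}
\newcommand{\tU}{\widetilde U}
\newcommand{\tX}{\widetilde X}
\newcommand{\tf}{\tilde f}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\cf}{\check f}
\newcommand{\cU}{\check U}

\begin{document}
\title[Undistortion of measure-preserving homeomorphisms]
{Quasimorphisms and undistortion in groups of measure-preserving homeomorphisms of surfaces}
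\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed connected surface other than the sphere and the projective plane, and let $\mu$ be a good measure on $S$. We prove that every element of infinite order in $\Homeo_0(S,\mu)$ is undistorted. The same holds for every compact surface with boundary, including the disc. This is the $C^0$ version, for these surfaces, of theorems of Polterovich and Franks--Handel on area-preserving diffeomorphisms. The proof uses monotone quasimorphisms on free groups which vanish on loops contained in discs with few punctures. We evaluate them on large random configurations.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

An element $f$ of a group is \emph{undistorted} if $\lim_n|f^n|/n>0$ for the word length of every finitely generated subgroup containing $f$. Undistortion is one of the main sources of restrictions on groups acting on surfaces. Polterovich \cite{Polterovich} proved that nontrivial Hamiltonian diffeomorphisms of a closed surface of genus at least two are undistorted in the Hamiltonian group. Franks and Handel \cite{FH} proved undistortion for measure-preserving $C^1$ diffeomorphisms of closed surfaces, with hypotheses on periodic points in genus zero and one. Both proofs use derivatives to control the image of a curve under a word in the generators.

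Homeomorphisms behave differently. Every homeomorphism of the sphere is distorted \cite{CF}, and so is every homeomorphism of a surface which is supported in a disc \cite{Militon}. A $C^0$ theorem must therefore use the invariance of the measure under the whole ambient group. Sufficient conditions for undistortion of homeomorphisms were derived from the Gambaudo--Ghys construction \cite{GG} by Brandenbursky, K\k edra, Marcinkowski and Shelukhin \cite{BKMS}, and for nonorientable surfaces by Brandenbursky \cite{Brandenbursky}. They require a nonzero value of a quasimorphism which vanishes on disc braids. See also \cite{GK} for other criteria, and \cite{Wang} for an action function of homeomorphisms defined under a boundedness hypothesis. We show that in the measure-preserving group no condition is needed.

\emph{Undistortion.}
A Borel probability measure is \emph{good} if it has no atoms and has full support. We write $\Homeo_0(S,\mu)$ for the identity component, in the $C^0$ topology, of the group of $\mu$-preserving homeomorphisms of $S$ which fix $\partial S$ pointwise.

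\begin{theorem}\label{thm:main}
Let $S$ be a closed connected surface, orientable or not, other than $S^2$ and $\mathbb{RP}^2$. Let $\mu$ be a good measure on $S$. Every element of infinite order in $\Homeo_0(S,\mu)$ is undistorted.
\end{theorem}

\begin{corollary}\label{cor:boundary}
Let $S$ be a compact connected surface with $\chi(S)<0$ or $\partial S\ne\emptyset$, and let $\mu$ be a good measure. Every nontrivial element of $\Homeo_0(S,\mu)$ is undistorted. In particular, this holds for area-preserving homeomorphisms of the disc.
\end{corollary}

\begin{corollary}\label{cor:algebra}
In the groups of Corollary~\ref{cor:boundary}, every nilpotent subgroup is abelian, and a relation $gf^pg^{-1}=f^q$ with $|p|\ne|q|$ implies $f=\id$.
\end{corollary}

Homogeneous quasimorphisms on $\Homeo_0(S,\mu)$ cannot prove these statements. If $g$ and $hgh^{-1}$ have disjoint supports, then every power of $[g,h]$ is a commutator, so all such quasimorphisms vanish on $[g,h]$.

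\emph{Products of small homeomorphisms.}
Fix a metric on $S$. For $\eps>0$, let $|f|_\eps$ be the least number of factors needed to write $f$ as a product of elements of $\Homeo_0(S,\mu)$ which move every point by less than $\eps$. It is finite because the group is connected. Word metrics of this kind were studied by Mann and Rosendal \cite{MR}. Theorem~\ref{thm:main} follows from a stronger statement.

\begin{theorem}\label{thm:small}
Let $S$ be a closed oriented surface of positive genus, let $\mu$ be a good measure, and let $\id\ne f\in\Homeo_0(S,\mu)$. If $S$ is the torus, assume that $f$ has zero mass flow. Then, for all sufficiently small $\eps>0$,
$$
\lim_{n\to\infty}\frac{|f^n|_\eps}{n}>0 .
$$
\end{theorem}

\emph{Monotone quasimorphisms.}
Polterovich's argument measures the signed area between an arc joining two fixed points and its image. For homeomorphisms this area need not exist. Moreover, a map supported in a tiny disc can change it by an arbitrary amount. We replace area by a quasimorphism which ignores small discs but retains positivity.

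Let $Y\subset\R^2$ be finite and let $k\ge1$. An element of $\pi_1(\R^2\setminus Y)$ is \emph{$k$-small} if it is freely homotopic to a loop in an open topological disc containing at most $k$ points of $Y$. It is \emph{positive of weight $m$} if it is freely homotopic to the counterclockwise boundary of a closed disc containing $m$ points of $Y$.

\begin{theorem}\label{thm:qm}
There is a universal constant $C_0$ with the following property. Let $Y\subset\R^2$ have $N$ points and let $1\le k\le N$. There is a homogeneous quasimorphism $\Phi$ on $\pi_1(\R^2\setminus Y)$, of defect at most $C_0N$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Phi$ vanishes on $k$-small elements;
\item $\Phi(\lambda\beta)\ge\Phi(\lambda)$ for every $\lambda$ and every positive $\beta$;
\item $\Phi(\lambda\beta)\ge\Phi(\lambda)+k$ for every $\lambda$ and every positive $\beta$ of weight at least $8k$.
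\end{enumerate}
\end{theorem}

We obtain $\Phi$ from the Calabi quasimorphism of Entov and Polterovich \cite{EP}. A related use of that quasimorphism, for motions of discs, appears in Khanevsky's work \cite{Khanevsky}.

To prove Theorem~\ref{thm:small}, we take for $Y$ a random sample of $\mu$ in the universal cover. Its size is chosen after a factorization of $f^n$, so no integrability of braids is required. We then compute one loop in two ways. The factorization writes it as a product of $O(|f^n|_\eps)$ small loops. A leaf of Le Calvez's transverse foliation \cite{LC} writes it as a product of positive loops, $n$ of which have large weight.

Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:qm} proves Theorem~\ref{thm:qm}. Section~\ref{sec:recurrence} finds an invariant set of finite measure in the universal cover, and Section~\ref{sec:loops} estimates loops formed by small homeomorphisms. Section~\ref{sec:proof} proves the remaining statements.

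\section{Preliminaries: lifts, quasimorphisms and transverse foliations}\label{sec:prelim}

\emph{Lifts.}
Unless stated otherwise, $S$ is closed and oriented, of positive genus, with a flat or hyperbolic metric. Its universal cover $\tS$ is a plane whose distance $d$ is convex. We write $\tmu$ for the lift of $\mu$. We always take $\eps$ smaller than the injectivity radius. A homeomorphism moving points by less than $\eps$ then has a lift with the same property.

We consider only lifts which commute with the deck transformations. In genus at least two, each $f\in\Homeo_0(S,\mu)$ has exactly one such lift. On the torus, the $\mu$-average of $\tf-\id$ is well defined in $\R^2/\Z^2$. This is the mass flow homomorphism \cite{Fathi}. A lift $\tf$ is \emph{sublinear} if
$$
\sup_{x\in\tS}d(\tf^nx,x)=o(n).
$$

\emph{Quasimorphisms.}
The defect of a function $\Phi$ on a group is the supremum of $|\Phi(ab)-\Phi(a)-\Phi(b)|$. A quasimorphism is a function of finite defect. It is homogeneous if $\Phi(a^n)=n\Phi(a)$ for all $n\in\Z$. In that case it is conjugation invariant and additive on commuting elements \cite{Calegari}. In particular, it descends to the quotient by a central subgroup on which it vanishes.

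Let $\omega$ be an area form on $S^2$ of total area $2h$. For a Hamiltonian $H$, put
$$
\langle H\rangle=\frac1{2h}\int_0^1\!\!\int_{S^2}H_t\,\omega\,dt .
$$
Entov and Polterovich \cite{EP} constructed a homogeneous quasimorphism $\psi$ on $\Ham(S^2,\omega)$ with the following properties, after a choice of sign. If $u$ is the time-one map of $H$, then for every $g$
\begin{equation}\label{eq:stability}
\int_0^1\min H_t\,dt\le\psi(gu)-\psi(g)+\langle H\rangle\le\int_0^1\max H_t\,dt .
\end{equation}
This is called stability in \cite{EPZ}. If $H$ is supported in a disc of area less than $h$, then
\begin{equation}\label{eq:calabi}
\psi(u)+\langle H\rangle=0 .
\end{equation}
By rescaling, the defect of $\psi$ is a universal constant times $h$.

\emph{Transverse foliations.}
Let $f$ be the endpoint of an isotopy starting at the identity. By \cite{BCL}, this isotopy is homotopic to a \emph{maximal} isotopy $I$. This means the following. Let $X$ be the closed set of points fixed throughout $I$, let $U$ be a component of $S\setminus X$, and let $\cU$ be its universal cover. Then the lift of $I$ to $\cU$ ends at a map $\cf$ without fixed points.

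By Le Calvez's theorem \cite{LC}, there is an oriented topological foliation of $S\setminus X$ such that every $\check z\in\cU$ is joined to $\cf\check z$ by a \emph{transverse} path, that is, a path crossing the leaves from right to left. The leaves in $\cU$ are properly embedded lines, and a transverse path meets each of them at most once. The map $\cf$ sends the closed left side of each leaf into its open left side. Concatenating transverse paths along the orbit of $\check z$ gives its \emph{trajectory} $\Gamma(\check z)$. The ordered set of leaves that it meets is independent of the choices. We use two elementary facts; see \cite[Section~3]{LT1}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item If a transverse path meets a leaf $\phi$ before a leaf $\phi'$, then any point of $\phi$ is joined to any point of $\phi'$ by a transverse path.
\item If $\Gamma(\check z)$ meets a leaf, then the trajectories of all points near $\check z$ meet this leaf within a uniformly bounded time.
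\end{enumerate}

Two trajectories $\Gamma_1,\Gamma_2$ \emph{cross} if they meet a common leaf $\phi$, diverge both before and after it, and do so in opposite orders. Precisely, $\Gamma_i$ meets leaves $\phi_i^-$ before $\phi$ and $\phi_i^+$ after $\phi$; in each triple $(\phi,\phi_1^\pm,\phi_2^\pm)$ no leaf separates the other two; and $\phi_1^-,\phi_2^-$ are ordered along $\phi$ oppositely to $\phi_1^+,\phi_2^+$. This is the transverse intersection of \cite{LT1}. By (F2), crossing persists for nearby points. We need the following part of the forcing theory of Le Calvez and Tal.

\begin{theorem}[{\cite[Theorem~M]{LT2}}]\label{thm:forcing}
If $\Gamma(\check z)$ crosses $T\Gamma(\check z)$ for a deck transformation $T$ of $\cU$, then $\cf^{\,q}\check w=T^p\check w$ for some $\check w\in\cU$, $q\ge1$ and $p\ne0$.
\end{theorem}

\section{Monotone quasimorphisms on free groups}\label{sec:qm}

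Fix $Y$, $N$ and $k$ as in Theorem~\ref{thm:qm}, and a base point $*\notin Y$. Choose a closed disc $\D$ containing $Y\cup\{*\}$ in its interior. Remove disjoint small discs, called \emph{holes}, around these $N+1$ points, and denote the resulting surface by $\Sigma$.

Give mass $1$ to each hole around a point of $Y$, and mass $N$ to the hole around $*$. For a simple closed curve $c\subset\operatorname{int}\Sigma$, let $a(c)$ be the total mass that it encloses. Put
$$
h=N+k+\tfrac12 .
$$
Let $\Mod(\Sigma)$ be the mapping class group relative to the boundary, and let $T_c$ be the Dehn twist about $c$. The next lemma holds for either convention on the handedness of twists.

\begin{lemma}\label{lem:twists}
There is a homogeneous quasimorphism $\Phi$ on $\Mod(\Sigma)$, of defect at most $C_0N$, with the following properties for all $g\in\Mod(\Sigma)$.
\begin{enumerate}[label=\textup{(\alph*)}]
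\item $\Phi$ vanishes on classes supported inside a curve $c$ with $a(c)<h$.
\item If $c_1,\ldots,c_m$ bound disjoint discs in $\D$, then
$$
0\le\Phi(gT_{c_1}\cdots T_{c_m})-\Phi(g)\le\max_i a(c_i).
$$
\item $\Phi(gT_c)\ge\Phi(g)+a(c)-h$ for every $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\D$ as a subset of $S^2$, and fix an area form $\omega$ on $\Sigma$ of area one. For $0<\eta<\frac14$, extend $\eta\omega$ to an area form $\omega_\eta$ on $S^2$ such that the area of each hole is its mass and the total area is $2h$.

Let $u$ be generated by a Hamiltonian $H$ compactly supported in $\operatorname{int}\D$. Put
$$
\zeta_\eta(u)=\psi(u)+\langle H\rangle,
$$
computed with $\omega_\eta$. The second term is a multiple of the Calabi homomorphism of the disc. Thus $\zeta_\eta$ is a homogeneous quasimorphism of defect at most $C_0N$. By \eqref{eq:stability},
\begin{equation}\label{eq:zeta}
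\int_0^1\min H_t\,dt\le\zeta_\eta(gu)-\zeta_\eta(g)\le\int_0^1\max H_t\,dt .
\end{equation}

Let $\mathcal D$ be the group of $\omega$-preserving diffeomorphisms of $\Sigma$ which are the identity near $\partial\Sigma$. Extend its elements by the identity. They preserve every $\omega_\eta$, and $\zeta_\eta$ is defined on them. By Moser's argument, $\pi_0\mathcal D=\Mod(\Sigma)$.

Since $\Sigma$ is planar, an isotopy in $\mathcal D$ is generated, with respect to $\omega$, by a Hamiltonian $K$ which is locally constant near $\partial\Sigma$ and zero near $\partial\D$. With respect to $\omega_\eta$ it is generated by $\eta K$, extended by constants. By \eqref{eq:zeta}, the values of $\zeta_\eta$ on two fixed representatives of a mapping class differ by $O(\eta)$.

Represent $T_c$ by a rotationally symmetric twist in an outer collar of $c$. Let $p:S^2\to[0,2h]$ be an area coordinate for $\omega_\eta$. Choose it so that its level sets include the circles of this collar and $p=0$ at a point inside $c$. Its Hamiltonian flow is a circle action of period one. Choose the sign of $\omega$ to match the handedness of the twists. Then the twist is generated by a convex function $H_c$ of $p$, which has slope $-1$ inside $c$ and vanishes beyond the collar. It satisfies
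$$
\max\{0,\,a(c)-p\}\le H_c\le a(c)+\eta .
$$
For curves bounding disjoint discs, these Hamiltonians have disjoint supports. Hence \eqref{eq:zeta} gives (b) for $\zeta_\eta$, up to an error $\eta$.

Dehn twists generate $\Mod(\Sigma)$. It follows that $\zeta_\eta(u)$ stays bounded as $\eta\to0$, for each $u\in\mathcal D$. Define $\Phi$ as the limit of $\zeta_\eta$ along an ultrafilter converging to $0$. It is a homogeneous quasimorphism on $\Mod(\Sigma)$ satisfying (b). Property (a) follows from \eqref{eq:calabi}.

For (c), put $K=H_c-(a(c)-p)$. Then $K\ge0$, and $K$ has the same time-one map $u$ on the sphere as $H_c$. Also $\langle H_c\rangle-\langle K\rangle=a(c)-h$. Applying \eqref{eq:stability} to $K$ gives
$$
\zeta_\eta(gu)-\zeta_\eta(g)=\psi(gu)-\psi(g)+\langle H_c\rangle\ge a(c)-h.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
The twists about the holes are central in $\Mod(\Sigma)$, and $\Phi$ vanishes on them by (a). Hence $\Phi$ descends to the pure braid group on $Y\cup\{*\}$. Restrict it to $\pi_1(\R^2\setminus Y,*)$, embedded by pushing the point $*$.

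Let $\beta$ follow a simple tail from $*$ to a disc $D$, go once counterclockwise around $D$, and return along the tail. With the appropriate handedness, its push is
$$
T_{c^+}T_c^{-1},
$$
where $c=\partial D$, and $c^+$ bounds a regular neighborhood of the union of $D$ and the tail \cite[Section~4.2]{FM}. Note that $a(c^+)=N+a(c)$. Since $\Phi$ is conjugation invariant, it suffices to check each assertion for one representative of each conjugacy class of small or positive elements.

A $k$-small element is conjugate to a push supported inside a curve of mass at most $N+k<h$. This proves (i).

If $D$ contains one point of $Y$, then $T_c$ is trivial in the braid group. So (b) proves (ii) in weight one. Every positive element is a product of positive elements of weight one, and (ii) follows.

Suppose that the weight is at least $8k$, hence at least $6k+2$. Up to conjugacy, the element is a product of $\beta_1\beta_2$ and of positive elements of weight one. Here $\beta_1,\beta_2$ go around disjoint discs, each containing $3k+1$ points, along tails which meet only at $*$. The curves $c_1,c_2$ are disjoint from $c_1^+$ and $c_2^+$. The push along $\beta_1\beta_2$ is therefore
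$$
T_{c_1^+}T_{c_2^+}\,(T_{c_1}T_{c_2})^{-1}.
$$
By (c), each of the first two factors increases $\Phi$ by at least $2k+\frac12$. By (b), the last factor decreases it by at most $3k+1$. The net increase is at least $k$, which proves (iii).
\end{proof}

\section{Recurrence in the universal cover}\label{sec:recurrence}

In this section $\id\ne f\in\Homeo_0(S,\mu)$ has a sublinear lift $\tf$. Choose a maximal isotopy $I$ whose lift to $\tS$ ends at $\tf$, and a transverse foliation. Let $\tX$ be the preimage of $X$ in $\tS$. For a component $U$ of $S\setminus X$, let $\iota:\pi_1(U)\to\pi_1(S)$ be induced by inclusion.

The first lemma is a form of Le Calvez's gradient-like property \cite{LC}.

\begin{lemma}\label{lem:proper}
For every compact transverse path in $U$, the number of times that a leaf meets it is bounded independently of the leaf. Every leaf is a properly embedded line in $U$.
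\end{lemma}

\begin{proof}
Fix $\check x\in\cU$. Choose a short transverse arc $\check\tau$ through $\check x$ and a small disc $\check B$ around $\check x$. We may assume that for each $y\in\check B$, the trajectory from $\cf^{-1}y$ to $\cf y$ meets all leaves which meet $\check\tau$. Let $\tau$ and $B$ be their projections to $U$.

The first return of $f^3$ to $B$ assigns to almost every $y\in B$ a deck transformation $g(y)$. By (F1), $g(y)$ is represented by a closed transverse loop which begins with $\tau$.

The homological displacement of $f^3$ is a bounded function on $S$ with values in $H_1(S;\R)$. Its Birkhoff averages vanish by sublinearity, so its integral over every invariant set is zero. Apply this to the orbit of $B$. By Kac's formula, the homology class $[g(y)]\in H_1(S;\Z)$ is integrable over $B$ and has mean zero. Thus $0$ is a convex combination of finitely many of these classes, and the coefficients can be chosen rational. A suitable concatenation of the loops is therefore a closed transverse loop $c$ which contains $\tau$ and is null-homologous in $S$.

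The loop $c$ has a bounded winding function on $S\setminus c$. This function is monotone along every leaf and changes at each intersection with $c$. Hence no closed leaf meets $\tau$, and the number of intersections of a leaf with $\tau$ is uniformly bounded. Since $\check x$ was arbitrary, both assertions follow by compactness.
\end{proof}

The crossing arguments in the next proof follow those used in \cite[Section~3]{LT1} for recurrent transverse paths on the sphere.

\begin{proposition}\label{prop:finite}
There is a $\tf$-invariant Borel set $O\subset\tS\setminus\tX$ with $0<\tmu(O)<\infty$.
\end{proposition}

\begin{proof}
Since $f\ne\id$, there is a component $U$ of $S\setminus X$, and $\mu(U)>0$. Almost every $z\in U$ returns to each of its neighborhoods with positive frequency, in both directions of time. Fix such a point and a lift $\check z$, and put $\Gamma=\Gamma(\check z)$. For a small disc $\check B$ around $\check z$, list the returns as
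$$
\cf^{\,n_i}\check z\in g_i\check B,\qquad i\in\Z,\quad g_i\in\pi_1(U),\quad n_i=O(|i|).
$$
We show that, for a suitable $\check B$, the elements $\iota(g_i)$ take finitely many values for $i\ge0$ or for $i\le0$.

This will suffice. Indeed, there is then a compact set $C\subset\tS$ such that the forward or backward Birkhoff averages of $1_C$ have a positive limit on a subset of $\tS\setminus\tX$ of positive measure. By the ergodic theorem for $\sigma$-finite measures, this limit is invariant and integrable. Take for $O$ the part of a suitable superlevel set which lies outside $\tX$.

\emph{Case 1: $\Gamma$ crosses a translate $T\Gamma$.}
Choose $\check B$ so that $\Gamma$ crosses $T\Gamma(y)$ for every $y\in\check B$. Then $\Gamma$ crosses $Tg_i^{-1}\Gamma$ for every $i$. Nontrivial elements of $\pi_1(S)$ have positive translation length on $\tS$. Theorem~\ref{thm:forcing} and sublinearity therefore give $\iota(Tg_i^{-1})=1$. So $\iota(g_i)$ is constant.

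\emph{Case 2: no two translates of $\Gamma$ cross.}
By recurrence and (F2), $\Gamma$ meets a leaf $\check\phi$ and later a translate $T\check\phi$, with $T\ne1$. By (F1), there is a $T$-invariant transverse line $\check c$ meeting $\check\phi$. Parametrize it by $\R$, so that $T$ acts as translation by one. Its projection $c$ is a closed transverse loop.

Let $A$ be the union of the leaves which meet $\check c$. Every other leaf lies on one of the two sides of $\check c$, which we call upper and lower. A translate of $\Gamma$ meets the leaves of $A$ over an interval of parameters, and it does not return to $A$ after leaving it.

Suppose first that some $g\Gamma$ stays in $A$ for all large positive times. The case of negative times is the same. By (F2), we may choose $\check B$ so that $\Gamma$ meets $g_i\check\phi$ within a bounded time of $n_i$. In particular, each value of $g_i$ occurs a bounded number of times. For large $i$, the leaf $gg_i\check\phi$ meets $\check c$. By Lemma~\ref{lem:proper}, we have $gg_i=T^{k_i}h_i$ with $h_i$ in a finite set. Consequently $\max_{i\le j}|k_i|$ grows at least linearly in $j$. Sublinearity forces $\iota(T)=1$, and $\iota(g_i)$ takes finitely many values.

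It remains to exclude the possibility that every translate of $\Gamma$ which meets $A$ enters from a side and exits to a side. In this situation the parameter intervals are bounded, by Lemma~\ref{lem:proper}. The interval of $\Gamma$ has length greater than one.

Suppose that $\Gamma$ enters and exits on the same side, say the upper one. Then $\Gamma$ and $T\Gamma$ share a leaf of $A$. The trajectory $T\Gamma$ enters from above after $\Gamma$ has entered, and $\Gamma$ exits upward before $T\Gamma$ does. Thus they cross, which is excluded. We may therefore assume that $\Gamma$ passes from the lower side to the upper side. A translate passing from the upper side to the lower side would share a leaf of $A$ with some $T^j\Gamma$, and would cross it. Hence every translate which changes sides does so upward.

For a coset $\langle T\rangle g$, let $e_g(n)\in\{0,1\}$ record the side of the last leaf outside $A$ met by $g\Gamma$ up to time $n$, with $1$ for the upper side. This is a nondecreasing function of $n$. It records the actual side of $g\cf^n\check z$ unless that point lies in $A$. By Lemma~\ref{lem:proper}, the number of exceptional cosets is bounded independently of $n$. Thus, up to a bounded error,
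$$
\sum_{\langle T\rangle g}\bigl(e_g(n)-e_g(0)\bigr)
$$
is the algebraic intersection number of $c$ with the path of $z$ under $n$ iterations of $I$. By sublinearity it is $o(n)$.

On the other hand, by (F2) we may choose $\check B$ so that each $g_i^{-1}\Gamma$ changes sides within a bounded time of $n_i$. Each coset changes sides at most once, and so accounts for a bounded number of indices $i$. The sum therefore grows at least linearly. This is a contradiction.
\end{proof}

\section{Small loops and small homeomorphisms}\label{sec:loops}

Let $Y\subset\tS$ have $N$ points and let $1\le k\le N$. For a loop $\lambda$ in $\tS\setminus Y$, let $\|\lambda\|_Y$ be the least number of $k$-small elements whose product is $\lambda$. This norm is conjugation invariant. It satisfies $\|g\lambda\|_{gY}=\|\lambda\|_Y$ for every homeomorphism $g$ of $\tS$. The quasimorphism of Theorem~\ref{thm:qm} satisfies
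\begin{equation}\label{eq:lipschitz}
|\Phi(\lambda)|\le C_0N\,\|\lambda\|_Y .
\end{equation}
We call $Y$ \emph{sparse} if every ball of radius $10\eps$ contains at most $k/2$ of its points. Geodesics are parametrized by $[0,1]$ with constant speed, and distances between paths are uniform distances.

\begin{lemma}\label{lem:thin}
Let $Y$ be sparse.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\alpha,\alpha'$ be paths in $\tS\setminus Y$ with the same endpoints, both within $3\eps$ of one geodesic segment. Then $\|\alpha'\alpha^{-1}\|_Y\le21N/k$.
\item If a loop in $\tS\setminus Y$ is a concatenation of $L$ paths of diameter at most $3\eps$, then its norm is bounded in terms of $L$ alone.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut the geodesic into pieces of length $\eps$, the last one possibly shorter. The open $4\eps$-neighborhood of a piece contains at most $k/2$ points of $Y$. Group consecutive pieces into segments whose open $4\eps$-neighborhoods contain at most $k$ points and, except for the last segment, more than $k/2$ points. A point lies in at most ten of these neighborhoods. Hence there are at most $20N/k+1$ segments.

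At each division point, join $\alpha$ to $\alpha'$ inside the ball of radius $4\eps$ by a path avoiding $Y$. This writes $\alpha'\alpha^{-1}$ as a product of conjugates of loops, one in each neighborhood. The neighborhoods are convex, so these loops are $k$-small.

(ii) Join the initial point to the other division points by geodesics, and cut each of them into $3L$ equal parts. By convexity, this divides the loop into $O(L^2)$ loops, each lying in a ball of radius $10\eps$. Perturb the auxiliary paths off $Y$.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $g=\tau s_\ell\cdots s_1$, where $\tau$ is an isometry of $\tS$ and each $s_i$ is a homeomorphism moving points by less than $\eps$. Suppose that $g$ fixes points $x,y$, and that all the sets
$$
Y,\qquad Y_0=g^{-1}Y,\qquad Y_i=s_i\cdots s_1Y_0\quad(1\le i\le\ell)
$$
are sparse. Let $\sigma$ be a path from $x$ to $y$, within $\eps$ of the geodesic, which avoids $Y\cup Y_0$. Then
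$$
\|\sigma\,(g\sigma)^{-1}\|_Y\le21(\ell+1)N/k .
$$
\end{proposition}

\begin{proof}
Put $g_i=s_i\cdots s_1$ and $\sigma_0=\sigma$. For $i\ge1$, choose a path $\sigma_i$ from $g_ix$ to $g_iy$ which avoids $Y_i$ and is within $\eps$ of the geodesic. By convexity, $s_i\sigma_{i-1}$ is within $3\eps$ of the same geodesic. Lemma~\ref{lem:thin}(i) gives
$$
\|\sigma_i(s_i\sigma_{i-1})^{-1}\|_{Y_i}\le21N/k .
$$
It gives the same bound for $\|\sigma(\tau\sigma_\ell)^{-1}\|_Y$. Transport the $i$-th loop by $gg_i^{-1}$, which sends $Y_i$ to $Y$. The product of these $\ell+1$ loops telescopes to $\sigma(g\sigma)^{-1}$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:small}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
In genus at least two, let $\tf$ be the unique lift of $f$. Then $\sup_xd(\tf^nx,x)\le\eps|f^n|_\eps$. On the torus, choose the lift of zero mean displacement. The range of $\tf^n-\id$ has diameter at most $2\eps|f^n|_\eps$, and its mean is zero. Hence $\sup_xd(\tf^nx,x)\le2\eps|f^n|_\eps$. In both cases the left side is subadditive in $n$. The theorem therefore holds unless $\tf$ is sublinear.

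Assume that $\tf$ is sublinear, and use the notation of Section~\ref{sec:recurrence}.

\emph{Step 1: choices independent of $n$.}
Each component of $\tS\setminus\tX$ is $\tf$-invariant. We may thus assume that the set $O$ of Proposition~\ref{prop:finite} lies in one component $\tU$. Put $m=\tmu|_O$ and $M=m(O)$. From now on we regard $\cU$ as the universal cover of $\tU$.

Choose a recurrent point of $\tf$ in the support of $m$ and in $\tU$, with a lift $\check z$. Uncountably many leaves separate $\check z$ from $\cf\check z$. Choose one of them, $\check\phi$, whose projection $\phi\subset\tU$ has measure zero. By Lemma~\ref{lem:proper}, $\phi$ is a properly embedded line in $\tU$.

Recurrence, (F1) and (F2) give a closed transverse loop $c\subset\tU$ which lifts to a properly embedded line $\check c$ crossing $\check\phi$. In particular $\tU$ is not simply connected, so $\tX\ne\emptyset$.

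The point $\cf\check z$ lies strictly between $\check\phi$ and $\cf\check\phi$. Choose a small closed disc $\check B$ around it in this strip, which projects homeomorphically onto a disc $B\subset\tU$ with $\tmu(\partial B)=0$. Then $b=m(B)>0$. Put
$$
\theta=\frac{b}{20M}.
$$
Let $\eps$ be so small that every ball of radius $20\eps$ has $\tmu$-measure less than $\theta b/8$.

Finally, choose closed discs $K\subset\operatorname{int}K'\subset K'\subset\tU$ with
$$
m(\tS\setminus\operatorname{int}K)<b/4 .
$$
To obtain $K$, take finitely many disjoint discs carrying most of $m$ and join them by thin bands. Choose a compact segment $\gamma_0\subset\phi$, with endpoints $x_-$ and $x_+$, such that the two remaining closed half-leaves miss $K'$. The constants $C_1,C_2$ below depend only on these choices.

\emph{Step 2: the configuration.}
Fix $n$, and write $f^n$ as a product of $\ell=|f^n|_\eps$ factors moving points by less than $\eps$. Lifting gives $\tf^n=\tau s_\ell\cdots s_1$, where $\tau$ is a deck transformation. All these maps preserve $\tmu$. Put
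$$
E=O\cap\operatorname{int}K\cap\tf^n(\operatorname{int}K).
$$
Since $m$ is invariant, $m(E\cap\tf^jB)\ge b/2$ for every $j$.

Let $Y$ consist of $N$ independent random points of $E$, distributed according to the normalized measure $m|_E$. Put $k=\lfloor\theta N\rfloor$. A random point lies in $\tf^jB$ with probability at least $10\theta$. Its image under any $\tmu$-preserving map lies in a given ball of radius $20\eps$ with probability less than $\theta/4$.

The set $E$ is bounded. To verify sparseness of finitely many images of $Y$, it therefore suffices to control finitely many balls of radius $20\eps$. By the law of large numbers, for large $N$ we can choose $Y$ with the following properties:
\begin{itemize}
\item $Y$ has $N$ distinct points, and $N/k\le2/\theta$;
\item each disc $\tf^jB$, $0\le j<n$, contains at least $8k$ points of $Y$;
\item the sets $Y$, $Y_0=\tf^{-n}Y$ and $s_i\cdots s_1Y_0$ are sparse;
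\item $Y$ avoids $\phi$, $\tf^n\phi$ and the boundaries of the discs $\tf^jB$.
\end{itemize}
Both $Y$ and $Y_0$ lie in $\operatorname{int}K$. Let $\Phi$ be the quasimorphism of Theorem~\ref{thm:qm} for $Y$ and $k$.

\emph{Step 3: the loop.}
Let $P$ be the closed strip in $\cU$ between $\check\phi$ and $\cf^n\check\phi$. It contains the pairwise disjoint discs $\cf^j\check B$, $0\le j<n$. Choose a compact connected set $P_0\subset P$ containing these discs and the point $\check\phi\cap\check c$. Choose a compact connected subsurface $Z\subset\tU$ containing $K$, $c$ and the projection of $P_0$. Choose a compact segment $J\subset\phi$, containing $\gamma_0$, such that $\phi\setminus J$ and $\tf^n(\phi\setminus J)$ miss $Z$.

Take points $r$ and $q$ on the two half-leaves of $\phi\setminus J$, with $r$ on the side of $x_-$. Join them by geodesics $e_r,e_q$ to nearest points $r_0,q_0\in\tX$. These geodesics have bounded length, since $\tX$ is invariant under the deck group. As $r$ and $q$ tend to the ends of $\phi$, the geodesics leave every compact subset of $\tS\setminus\tX$. The lifted isotopy $I$ preserves $\tS\setminus\tX$. Hence we may choose $r,q$ so that, during $n$ iterations of $I$, the arcs $e_r$ and $e_q$ never meet $Z\cup J\cup\tf^nJ$.

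Let $\gamma$ be the path from $r_0$ to $q_0$ formed by $e_r$, the leaf segment $\phi[r,q]$, and $e_q$. Its endpoints are fixed by $\tf$. Put
$$
\lambda=\gamma\,(\tf^n\gamma)^{-1}\in\pi_1(\tS\setminus Y).
$$

\emph{Step 4: the lower bound.}
Let $p_r,p_q$ be the paths of $r,q$ under $n$ iterations of $I$. By the choice of $r$ and $q$, the loop $\lambda$ is freely homotopic in $\tS\setminus Y$ to
\begin{equation}\label{eq:quad}
\phi[r,q]\cdot p_q\cdot(\tf^n\phi[r,q])^{-1}\cdot p_r^{-1}.
\end{equation}
This loop lifts to a closed loop in $\cU$, with two sides on $\check\phi$ and $\cf^n\check\phi$.

Let $\check Z$ be the preimage of $Z$ in $\cU$. Each of its components contains a lift of $c$, and so is noncompact. Hence every component of $\cU\setminus\check Z$ is simply connected.

Let $\check J\subset\check\phi$ be the lift of $J$. The lift of $p_q$ lies in a component $V_+$ of $\cU\setminus\check Z$. So do the half-lines of $\check\phi\setminus\check J$ and $\cf^n(\check\phi\setminus\check J)$ which contain its endpoints. Define $V_-$ in the same way using $p_r$. These two components are different, because $\check c\subset\check Z$ separates the two ends of $\check\phi$.

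The lift of $p_q$ contains an arc which runs across $P$ from one boundary line to the other. The endpoints of this arc lie in $V_+$ and avoid $\check J\cup\cf^n\check J$. They therefore lie on the two half-lines in $V_+$. The same holds for $p_r$ and $V_-$. The two arcs are disjoint and cut off a closed disc $R\subset P$ containing $\check J$. They avoid the connected set $P_0$, which meets $\check J$. Thus $P_0\subset R$.

The sets $V_\pm$ are simply connected and contain no lifts of points of $Y$. Consequently, in the complement of these lifts, the lift of \eqref{eq:quad} is freely homotopic to $\partial R$ with one of its orientations.

In this complement, the positively oriented curve $\partial R$ is a product of conjugates of the curves $\partial(\cf^j\check B)$, $0\le j<n$, and of positive circles around the finitely many remaining punctures in $R$. Project to $\tS$. We find that $\lambda$ or $\lambda^{-1}$ is a product of positive elements, $n$ of which have weight at least $8k$. Parts (ii) and (iii) of Theorem~\ref{thm:qm} give
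\begin{equation}\label{eq:lower}
|\Phi(\lambda)|\ge kn .
\end{equation}

\emph{Step 5: the upper bound.}
Choose a path $\sigma$ from $r_0$ to $q_0$ which avoids $Y\cup Y_0$ and is within $\eps$ of the geodesic. Put $\kappa=\gamma\sigma^{-1}$. Then
\begin{equation}\label{eq:three}
\lambda=\kappa\cdot\sigma(\tf^n\sigma)^{-1}\cdot(\tf^n\kappa)^{-1}.
\end{equation}
The middle factor is controlled by Proposition~\ref{prop:upper}. We claim that
\begin{equation}\label{eq:ends}
|\Phi(\kappa)-\Phi(\tf^n\kappa)|\le C_1N .
\end{equation}

Fix a metric ball $\mathcal B$, independent of $n$, with $K'\cup\gamma_0$ in its interior. The point $r_0$ lies outside $K'$. Join it to $x_-$ by a path $u_-$ which first goes radially to $\mathcal B$, if necessary, and then follows a path of uniformly bounded length in $\mathcal B\setminus K$. Join $x_+$ to $q_0$ by a path $u_+$ of the same kind, traversed backwards. Put
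$$
\kappa'=u_-\gamma_0u_+\sigma^{-1}.
$$
Radial retraction onto $\mathcal B$ is $1$-Lipschitz and sends geodesics to paths of uniformly bounded length. It deforms $\kappa'$, moving only points outside $K$, to a concatenation of a bounded number of paths of diameter at most $3\eps$. By Lemma~\ref{lem:thin}(ii), the norms $\|\kappa'\|_Y$ and $\|\tf^n\kappa'\|_Y=\|\kappa'\|_{Y_0}$ are bounded independently of $n$ and $N$.

Apart from $\gamma_0$, the path $\gamma$ lies in the annulus $\tS\setminus K$. Hence $\kappa$ is a product of $\kappa'$ and of conjugates of $(\partial K)^{j_-}$ and $(\partial K)^{j_+}$, for some integers $j_\pm$. This identity holds, with the same integers, in the complements of both $Y$ and $Y_0$.

The discs $K$ and $\tf^nK$ both contain $Y$. Their boundaries are therefore conjugate in $\pi_1(\tS\setminus Y)$. By homogeneity and \eqref{eq:lipschitz}, each of $\Phi(\kappa)$ and $\Phi(\tf^n\kappa)$ differs from $(j_-+j_+)\Phi(\partial K)$ by at most a constant times $N$. This proves \eqref{eq:ends}.

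Combining \eqref{eq:lipschitz}, \eqref{eq:lower}, \eqref{eq:three}, \eqref{eq:ends} and Proposition~\ref{prop:upper}, we obtain
$$
kn\le21C_0(\ell+1)\frac{N^2}{k}+(C_1+2C_0)N .
$$
Since $N/k\le2/\theta$, it follows that $n\le C_2(|f^n|_\eps+1)$ for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In a finitely generated subgroup, $|\cdot|_\eps$ is at most a constant multiple of word length. So Theorem~\ref{thm:small} proves the assertion for oriented surfaces of genus at least two, and for elements of zero mass flow on the torus.

Let $f$ be any element of infinite order on the torus. If its mass flow has infinite order, then $f$ is undistorted, because elements of infinite order in a finitely generated abelian group are undistorted. Otherwise a nontrivial power of $f$ has zero mass flow. That power is undistorted, and hence so is $f$.

If $S$ is nonorientable, take the orientation-preserving lifts to the orientation double cover, with the normalized lift of $\mu$. This gives a continuous injective homomorphism into the corresponding group of the cover. The cover has positive genus, and the assertion follows.
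\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:boundary} and~\ref{cor:algebra}]
If $S$ is closed and $\chi(S)<0$, apply Theorem~\ref{thm:small} to $S$ or to its orientation cover. It applies to every nontrivial element. If $\partial S\ne\emptyset$, embed $S$ in a closed surface of negative Euler characteristic. Extend $\mu$ by an area measure on the complement, normalize, and extend homeomorphisms by the identity. This proves Corollary~\ref{cor:boundary}.

In particular, these groups are torsion-free. A nonabelian torsion-free nilpotent group contains the integral Heisenberg group, whose center is distorted. Finally, stable word length is conjugation invariant and homogeneous. A relation $gf^pg^{-1}=f^q$ with $|p|\ne|q|$ thus forces $f$ to have zero stable length in $\langle f,g\rangle$, and so $f=\id$.
\end{proof}

Our argument compares loops in a plane, and it does not apply to the sphere. For $C^1$ diffeomorphisms, the following question has a positive answer by \cite{FH}.

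\begin{question*}
Let $f\in\Homeo_0(S^2,\mu)$ be a nontrivial element with at least three fixed points. Is $f$ undistorted?
\end{question*}

\end{document}
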